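\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title{Approximating $L^2$-torsion and homology growth in the presence of amenable subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IF}{{\mathbb F}}
\newcommand{\cala}{{\mathcal A}}
\newcommand{\calb}{{\mathcal B}}
\newcommand{\calf}{{\mathcal F}}
\newcommand{\calm}{{\mathcal M}}
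\newcommand{\caln}{{\mathcal N}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\mg}{\operatorname{d}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\begin{abstract}
L\"uck proved that homology growth and torsion invariants of the total space of a
fibration vanish in the limit if Gottlieb's subgroup of the fiber has infinite
image in the deck group. We replace this central subgroup by any infinite
amenable normal subgroup acting nilpotently on the homology of the covering of the fiber,
and more generally by groups built from amenable groups through actions on complexes. No
finiteness condition is imposed on these subgroups. We show in addition that the
regulators are subexponential, that the Fuglede--Kadison determinant of every
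single differential is approximated by the finite coverings, and that the
$L^2$-torsion vanishes. In particular an infinite amenable normal subgroup forces
the torsion homology growth of a group of type $FP_\infty$ to vanish, which solves a problem of
Kar, Kropholler and Nikolov. It also forces the $L^2$-torsion of a sofic group with
finite classifying space to vanish, which proves a conjecture of L\"uck for sofic groups.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

We study integral homology and torsion invariants of finite coverings in the following situation.

\begin{setup}\label{set:Farber}
Let $G$ be a group and let $(G_i)_{i\in I}$ be a net of subgroups of finite
index satisfying Farber's condition: for every $g\ne1$ the proportion of points
of $G_i\backslash G$ fixed by $g$ tends to zero. Let $K$ be a field. For a
$G$-covering $\overline X\to X$ of a $CW$-complex put $X[i]=G_i\backslash\overline X$.
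\end{setup}

Inverse systems of normal subgroups of finite index with trivial intersection
are examples. For these L\"uck~\cite[Theorem~1.1]{L13} considered a fibration
$F\to X\to B$ such that Gottlieb's subgroup $G_1(F)$, which is central in
$\pi_1(F)$, has infinite image in $G$. He showed that the number of generators
and the logarithm of the order of the torsion of $H_n(X[i])$, as well as two torsion
invariants of $X[i]$, are $o([G:G_i])$. His estimates use that $G_1(F)$ is abelian.

For $L^2$-Betti numbers an infinite amenable normal subgroup is enough, by
Cheeger--Gromov~\cite{CG}. For torsion the following was known.
Kar--Kropholler--Nikolov~\cite[Corollary~2]{KKN} proved that torsion homology growth
vanishes if the group itself is amenable, and posed the case of an infinite
amenable normal subgroup as a problem. Aspherical manifolds with amenable covers of small multiplicity were treated by
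Sauer~\cite{Sauer}. The cheap rebuilding property of
Ab\'ert--Bergeron--Fr\c{a}czyk--Gaboriau~\cite{ABFG} handles cocompact actions
whose isotropy groups are built from $\IZ$.
Li--L\"oh--Moraschini--Sauer--Uschold~\cite{LLMSU1} allow amenable isotropy groups of
finite type at the vertices, and note that a general combination theorem for
amenable isotropy groups is missing; in~\cite{LLMSU2} they treat direct products with an
amenable factor. The $L^2$-torsion of a group with finite classifying space vanishes if the group is
non-trivial and amenable, by Li--Thom~\cite[Theorem~1.3]{LT}, or if it satisfies the
Determinant Conjecture and has a non-trivial elementary amenable subnormal subgroup, by
Wegner~\cite{Wegner}. A sum formula for cocompact actions is given by Hughes--L\"uck~\cite{HL}.
On the negative side, Kammeyer~\cite{Kam} recently showed that neither
Fuglede--Kadison determinants nor $L^2$-torsion are approximated by finite coverings in general,
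even if $G$ is the Heisenberg group.

Theorem~\ref{the:main} extends all assertions of L\"uck's theorem to amenable normal
subgroups and to larger classes of groups $\cala_d$, and removes the additional hypotheses from
his assertion about $L^2$-torsion. It also has two new conclusions, about
regulators and about individual determinants. The latter shows that Kammeyer's phenomenon does not
occur for these spaces. Consequences for groups and aspherical spaces are drawn in
Subsections~\ref{subsec:groups} and~\ref{subsec:aspherical}.

\section{Statement of results}

\subsection{Main result}

\begin{definition}[The classes $\cala_d$]\label{def:classes}
Let $(\cala_d)_{d\ge0}$ be the smallest sequence of classes of groups with the following two properties.
\begin{enumerate}
\item[(A1)] $\cala_0$ contains all infinite groups, and every $\cala_d$ contains all infinite amenable groups.
\item[(A2)] A group $N$ lies in $\cala_d$ if there is a non-empty $N$-$CW$-complex $\Omega$ with
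$\widetilde H_k(\Omega)=0$ for $k\le d-1$ such that for $p\le d$ the isotropy group of
every $p$-cell lies in $\cala_{d-p}$.
\end{enumerate}
Put $\cala_\infty=\bigcap_{d\ge0}\cala_d$.
\end{definition}

A group acts \emph{nilpotently} on a module if the module has a finite filtration
by submodules with trivial action on the successive quotients. Homology has
integer coefficients unless stated otherwise, and $\mg$ is the minimal number of
generators. Fibrations are understood up to homotopy, so $X$ may be any
$CW$-model of the total space. We write $c_n^{(2)}$ and $c_n[i]$ for the differentials
of the cellular $L^2$-chain complex of $\overline X$ and the cellular chain complex of $X[i]$. The remaining notation is
recalled after the theorem.

\begin{theorem}[Fibrations]\label{the:main}
Let $F\to X\to B$ be a fibration of connected $CW$-complexes, let
$\phi\colon\pi_1(X)\to G$ be a homomorphism, and let $\overline X\to X$ be its
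$G$-covering. Let $H\subseteq G$ be the image of $\pi_1(F)$ and let $\overline F\to F$
be the corresponding $H$-covering. Let $d\ge0$ be such that $X$ has finite
$(d+1)$-skeleton. Suppose that $H$ has a normal subgroup $N\in\cala_d$, for instance an infinite amenable one,
which acts nilpotently on $H_q(\overline F)$ for $q\le d$.

Then in Setup~\ref{set:Farber} the following holds for all $n\le d$.
\begin{enumerate}
\item\label{main:mg} The homology growth vanishes:
\[
\lim_{i\in I}\frac{\mg(H_n(X[i]))}{[G:G_i]}=\lim_{i\in I}\frac{b_n(X[i];K)}{[G:G_i]}=0.
\]
\item\label{main:tors} The torsion growth vanishes:
\[
\lim_{i\in I}\frac{\ln|\tors(H_n(X[i]))|}{[G:G_i]}=0.
\]
\item\label{main:reg} The regulators are subexponential:
\[
\lim_{i\in I}\frac{\ln R_n(X[i])}{[G:G_i]}=0.
\]
\item\label{main:det} The determinants converge:
\[
\lim_{i\in I}\frac{\ln\det(c_{n+1}[i])}{[G:G_i]}=\ln{\det}_{\caln(G)}\bigl(c_{n+1}^{(2)}\bigr).
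\]
\item\label{main:rho} If $\dim(X)\le d$, then
\[
\lim_{i\in I}\frac{\rho^{(2)}(X[i];\caln(\{1\}))}{[G:G_i]}=\lim_{i\in I}\frac{\rho^{\IZ}(X[i])}{[G:G_i]}=0.
\]
\end{enumerate}
For the last assertion no subgroups $G_i$ are needed; it suffices that $G$ is sofic.
\begin{enumerate}\setcounter{enumi}{5}
\item\label{main:L2} We have $b_n^{(2)}(\overline X;\caln(G))=0$ for $n\le d$. If $\dim(X)\le d$,
then $\overline X$ is $\det$-$L^2$-acyclic and
\[
\rho^{(2)}(\overline X;\caln(G))=0.
\]
\end{enumerate}
\end{theorem}

For a linear map $f$ of Euclidean spaces, $\det(f)$ denotes the product of its non-zero
singular values, that is, its Fuglede--Kadison determinant over the trivial group.
Our conventions for $L^2$-invariants are those of~\cite{L02}. In particular
\[
\rho^{(2)}=\sum_{n\ge0}(-1)^n\ln\det(c_{n+1}),\qquad
\rho^{\IZ}=\sum_{n\ge0}(-1)^n\ln|\tors(H_n)|,
\]
where the determinant is taken over the relevant von Neumann algebra. Declare the cells to be
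orthonormal and identify real homology with the space of harmonic chains. The \emph{regulator} $R_n$ is the covolume of
$H_n/\tors(H_n)$ in this space; it is called $\det_{\caln(\{1\})}(\alpha_n)$ in~\cite{L13}.

\begin{remark}[Comparison with L\"uck's theorem]
Let $N$ be the image of $G_1(F)$ in $H$. By~\cite[Lemma~2.1]{L13} it is central,
and its elements act on $\overline F$ by maps homotopic to the identity. If it is
infinite, it satisfies our hypothesis for every $d$. So Theorem~\ref{the:main}
contains~\cite[Theorem~1.1]{L13}. There the vanishing of $\rho^{(2)}(\overline X;\caln(G))$
requires that $F$ and $B$ are finite and that $\rho^{(2)}(\overline F;\caln(H))=0$. By
assertion~\eqref{main:L2} a finite model for $X$ is enough.
Assertion~\eqref{main:reg} occurs in the abelian case as a step in L\"uck's proof, whereas
assertion~\eqref{main:det} seems to be new even in that case.
\end{remark}

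\begin{remark}[Sharpness]
The nilpotence condition cannot be dropped. Take $G=\IZ=\langle t\rangle$ and let $X=F$ be
$S^1\vee S^2$ with a $3$-cell attached along $t-2$. The second homology of the $i$-fold cyclic covering is
$\IZ/(2^i-1)$. Without nilpotence assertion~\eqref{main:det} fails as well, by~\cite{Kam}.

The range $n\le d$ cannot be enlarged. The right-angled Artin group of a flag triangulation of $\IR P^2$
lies in $\cala_1$: use the connected graph of cosets of the standard subgroups
$\IZ$ and $\IZ^2$, with edges given by inclusion. It has exponential torsion growth in degree
two by~\cite{AOS}.
\end{remark}

\subsection{Examples of groups in $\cala_d$}

In (A2) the action need not be cocompact and the isotropy groups need not be finitely generated.

\begin{example}\label{exa:classes}\
\begin{enumerate}
\item If $G$ has a normal subgroup $N\in\cala_\infty$, then $G\in\cala_\infty$; take $\Omega=E(G/N)$.
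Hence all groups with an infinite amenable subnormal subgroup lie in $\cala_\infty$.

\item Let $N\subseteq G$ be an amenable subgroup such that any $d+1$ conjugates of $N$ have infinite intersection
(compare~\cite{BFS}). Then $G\in\cala_d$; take for $\Omega$ the realization of the contractible simplicial set
whose set of $p$-simplices is $(G/N)^{p+1}$. Hence all groups with an infinite amenable commensurated subgroup
lie in $\cala_\infty$.

\item The fundamental group of any graph of groups whose vertex and edge groups lie in
$\cala_\infty$ lies in $\cala_\infty$; take the Bass--Serre tree.

\item\label{exa:classes:SL} Let $R$ be an infinite commutative integral domain and $m\ge2$. Then $\SL_m(R)\in\cala_{m-2}$.
Take the Tits building over the field of fractions, which is homotopy equivalent to a wedge of $(m-2)$-spheres by the
Solomon--Tits Theorem. The isotropy group of a flag meets the corresponding unipotent radical in a
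nilpotent normal subgroup. This subgroup is infinite: clearing denominators gives a matrix $A\ne0$ over $R$ in the Lie algebra of the
radical, and the subgroup contains $1+rA$ for all $r\in R$.
\end{enumerate}
\end{example}

\subsection{Homological growth of groups}\label{subsec:groups}

\begin{corollary}\label{cor:groups}
Let $G\in\cala_d$ be of type $FP_{d+1}$. Then in Setup~\ref{set:Farber} we have for $n\le d$
\[
\lim_{i\in I}\frac{\ln|\tors(H_n(G_i))|}{[G:G_i]}
=\lim_{i\in I}\frac{\mg(H_n(G_i))}{[G:G_i]}
=\lim_{i\in I}\frac{b_n(G_i;K)}{[G:G_i]}=0.
\]
In particular this holds if $G$ is of type $FP_{d+1}$ and has an infinite amenable normal subgroup, or
admits a $(d-1)$-acyclic $G$-$CW$-complex with infinite amenable isotropy groups.
\end{corollary}
\begin{proof}
If $BG$ has finite $(d+1)$-skeleton, apply Theorem~\ref{the:main} with $F=X=BG$ and $N=G$.
In general choose a free $\IZ G$-resolution of $\IZ$ which is finitely generated in degrees $\le d+1$ and discard
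the higher degrees. By Proposition~\ref{pro:classes} we can apply Proposition~\ref{pro:chain} to the result.
\end{proof}

This solves the problem posed in~\cite[Section~1]{KKN} for the homology of groups, and gives the combination theorem for amenable
isotropy groups asked for in~\cite[Section~1]{LLMSU1}. We do not prove that amenable groups have the
cheap rebuilding property~\cite[Question~10.21]{ABFG}; the proof does not need it.

\begin{example}
The group $\SL_m(\IF_q[t,t^{-1}])$ is of type $F_{2m-3}$ by the Rank Theorem~\cite{BKW}. By
Example~\ref{exa:classes}~\eqref{exa:classes:SL} its torsion homology growth vanishes in degrees $\le m-2$ along every Farber net.
The amenable groups used here are locally finite, so they are not finitely generated.
For $\SL_m(\IZ)$ the analogous statement is a theorem of~\cite{ABFG}. In that case Theorem~\ref{the:main} adds
the approximation of the determinants of the differentials $c_1,\dots,c_{m-1}$ of any classifying space of finite type.
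\end{example}

\subsection{$L^2$-torsion and the Approximation Conjectures}\label{subsec:aspherical}

The last part of~\cite[Conjecture~11.3]{L02} predicts that the universal covering of an aspherical closed manifold is
$\det$-$L^2$-acyclic with vanishing $L^2$-torsion whenever the fundamental group has an infinite amenable normal subgroup.

\begin{corollary}\label{cor:aspherical}
Let $X$ be a finite aspherical $CW$-complex with sofic fundamental group $G$. Suppose that $G$ has an
infinite amenable normal subgroup, or more generally that $G\in\cala_{\dim(X)}$. Then $\widetilde X$ is
$\det$-$L^2$-acyclic and $\rho^{(2)}(\widetilde X;\caln(G))=0$. In Setup~\ref{set:Farber}
all assertions of Theorem~\ref{the:main} hold in all degrees.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{the:main} with $F=X$, $N=G$ and $d=\dim(X)$.
\end{proof}

So the conjecture is true for sofic groups. We do not know how to remove soficity; Wegner's result on
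elementary amenable subgroups needs only the Determinant Conjecture, which sofic groups satisfy~\cite{ES}.
We also do not know whether every amenable group of finite cohomological dimension is elementary amenable; the corollary is independent of this question.

If $G$ is residually finite, Corollary~\ref{cor:aspherical} proves parts (1) and (3) of the Approximation
Conjecture~\cite[Conjecture~1.11]{L13} for $\widetilde X$ and, if $X$ is a closed manifold,
also~\cite[Conjecture~1.12]{L13}. We do not treat analytic torsion.

\section{Preliminaries}

This section contains the linear algebra and the standard facts on sofic approximations which we need.

\subsection{Lattices and regulators}

A \emph{lattice} is a finitely generated free abelian group $L$ with an inner product on $L_\IR=\IR\otimes L$.
Subgroups carry the induced inner product. Let $\vol(L)$ be the square root of the Gram determinant
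of a basis, with $\vol(0)=1$. Norms and determinants of homomorphisms refer to their
$\IR$-linear extensions. For a finite set $Y$ we regard $\IZ[Y]$ as a lattice with orthonormal basis $Y$.
We use the following elementary facts.
\begin{enumerate}
\item[(V1)] $\vol(L)\ge1$ for $L\subseteq\IZ[Y]$, since the Gram determinant is a positive integer.
\item[(V2)] If $A\subseteq L$ is a direct summand and $q$ is the orthogonal projection onto $A_\IR^\perp$, then
$\vol(L)=\vol(A)\vol(qL)$.
\item[(V3)] If $f$ is injective on $L_\IR$, then $\vol(fL)=\det(f|_{L_\IR})\vol(L)$.
If $L'\subseteq L$ has finite index, then $\vol(L')=[L:L']\vol(L)$.
\end{enumerate}

Chain complexes are concentrated in non-negative degrees. For a finite based free $\IZ$-chain complex $(C_*,c_*)$
let $Z_n$ be the cycles, $B_n$ the boundaries, and $\overline B_n=C_n\cap(B_n)_\IR$. The next lemma is well known,
see~\cite[Section~2]{BV} and~\cite[Section~2.2]{L13}.

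\begin{lemma}\label{lem:volumes}
We have
\begin{gather*}
|\tors(H_n)|=\frac{\vol(B_n)}{\vol(\overline B_n)},\qquad
R_n=\frac{\vol(Z_n)}{\vol(\overline B_n)},\\
\det(c_{n+1})=\vol(B_n)\vol(Z_{n+1})\ge1,\qquad
\rho^{(2)}=\rho^\IZ-\sum_{n\ge0}(-1)^n\ln R_n.
\end{gather*}
\end{lemma}
\begin{proof}
The first two formulas follow from (V3) and (V2). By (V2) the projection of $C_{n+1}$ to $(Z_{n+1})_\IR^\perp$ has volume
$\vol(Z_{n+1})^{-1}$, and $c_{n+1}$ maps it isomorphically onto $B_n$. So (V3) and (V1) give the third formula.
The last one follows from the others and $\vol(Z_0)=1$.
\end{proof}

\subsection{The height of a sublattice}

\begin{definition}[Height]
For lattices $L'\subseteq L$ define $\hgt(L:L')\in[0,\infty]$ as the infimum of
\[
\sum_{j=1}^m\bigl(1+\ln\max\{1,\|\lambda_j\|\}\bigr)
\]
over all chains $L=L_0\supseteq\dots\supseteq L_m=L'$, $m\ge0$, together with homomorphisms
$\lambda_j\colon L_{j-1}\to\IZ$ such that $L_j=\ker(\lambda_j)$.
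\end{definition}

\begin{lemma}\label{lem:height}\
\begin{enumerate}
\item\label{height:add} For $L''\subseteq L'\subseteq L$ we have $\hgt(L:L'')\le\hgt(L:L')+\hgt(L':L'')$.
\item\label{height:vol} For $L'\subseteq A\subseteq L$ we have
\[
\rk(L)-\rk(L')\le\hgt(L:L'),\qquad \ln\vol(L')\le\ln\vol(A)+\hgt(L:L').
\]
\item\label{height:ker} Let $U\ge1$ and let $u\colon L\to\IZ[Y]$ be a homomorphism of norm $\le U$. Let $\kappa\colon Y\to Y'$ be a map
taking $m$ different values and let $\kappa_*\colon\IZ[Y]\to\IZ[Y']$ be the induced map. Then
\[
\hgt\bigl(L:\ker(\kappa_*\circ u)\bigr)\le U\sqrt{m\,|Y|}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{height:add} Concatenate chains.

\eqref{height:vol} In each step of a chain the rank drops by at most one. Put $A_j=A\cap L_j$, so that $A_0=A$ and $A_m=L'$.
If $A_j\ne A_{j-1}$, then $A_{j-1}=A_j\oplus\IZ a$ with $\lambda_j(a)\neq0$. Let $q$ be the orthogonal projection onto
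$(A_j)_\IR^\perp$. Then $1\le|\lambda_j(a)|=|\lambda_j(qa)|\le\|\lambda_j\|\,\|qa\|$, and (V2) gives
$\vol(A_j)\le\|\lambda_j\|\vol(A_{j-1})$. Multiply these inequalities.

\eqref{height:ker} The lattice in question is the common kernel of the $m$ coordinates of $\kappa_*\circ u$ indexed by $y\in\kappa(Y)$.
The coordinate $y$ has norm at most $U|\kappa^{-1}(y)|^{1/2}$. Since $1+\ln x\le x$, the height is at most
$U\sum_y|\kappa^{-1}(y)|^{1/2}$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Integral fillings and determinants}

For $\delta>0$ put $\det_\delta(c)=\prod_\sigma(\sigma^2+\delta)^{1/2}$, where $\sigma$ runs through the
non-zero singular values of $c$, with multiplicity. In the next lemma it is essential that the factor with exponent $m/2$
does not involve $\Theta$.

\begin{lemma}\label{lem:filling}
Let $c\colon\IZ[Y]\to\IZ[Y']$ be a homomorphism of norm $\le\Lambda$. Let $P\subseteq\im(c)$ and $A\subseteq\ker(c)$ be subgroups, and put
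\[
m=\rk(\im(c))-\rk(P),\qquad b=\rk(\ker(c))-\rk(A).
\]
Suppose that there is a homomorphism $h\colon P\to\IZ[Y]$ of norm $\le\Theta$ such that $c\circ h$ is the inclusion. Then for $0<\delta\le1$
\[
{\det}_\delta(c)\le\vol(P)\vol(A)\,(1+\Lambda^2)^{m/2}\,(1+\Theta^2\Lambda^2)^{b/2}\,(1+\delta\Theta^2)^{|Y|/2}.
\]
\end{lemma}
\begin{proof}
Let $p$ be the orthogonal projection onto $E=\ker(c)_\IR^\perp$, and let $r$ be the orthogonal projection onto
$\ker(c)_\IR\cap A_\IR^\perp$. Then $r$ has rank $b$, and $q=p+r$ is the orthogonal projection onto $A_\IR^\perp$. Put $W=ph(P_\IR)$.
Since $cph=ch$ is the inclusion, $c$ maps $W$ isomorphically onto $P_\IR$ with inverse $ph$. Hence $W$ has codimension $m$ in $E$, and
\begin{equation}\label{eq:W}
\vol(P)=\det(c|_W)\vol(phP),\qquad \|w\|\le\Theta\|cw\|\quad\text{for }w\in W.
\end{equation}

Define $f\colon W\to\IR[Y]$ by $f(w)=w+rhc(w)$. It is injective and maps $phP$ onto $qhP$. Since the image of $r$ is orthogonal to $W$, we have
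$f^*f=\id+(rhc)^*(rhc)$, and $rhc$ has rank $\le b$ and norm $\le\Theta\Lambda$. So
$\det(f)\le(1+\Theta^2\Lambda^2)^{b/2}$. The sum $A+hP\subseteq\IZ[Y]$ is direct, and (V1), (V2), (V3) give
\[
1\le\vol(A\oplus hP)=\vol(A)\vol(qhP)=\vol(A)\det(f)\vol(phP).
\]
Together with~\eqref{eq:W} this shows
\begin{equation}\label{eq:detW}
\det(c|_W)\le\vol(P)\vol(A)\,(1+\Theta^2\Lambda^2)^{b/2}.
\end{equation}

The positive definite quadratic form $Q(x)=\|cx\|^2+\delta\|x\|^2$ on $E$ has determinant $\det_\delta(c)^2$. By Fischer's
inequality this is at most the product of the determinants of the restrictions of $Q$ to $W$ and to $E\cap W^\perp$.
On $W$ we have $Q(x)\le(1+\delta\Theta^2)\|cx\|^2$ by~\eqref{eq:W}, and everywhere $Q(x)\le(1+\Lambda^2)\|x\|^2$. Therefore
\[
{\det}_\delta(c)^2\le(1+\delta\Theta^2)^{\dim(W)}\det(c|_W)^2\,(1+\Lambda^2)^m.
\]
Now insert~\eqref{eq:detW} and $\dim(W)\le|Y|$.
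\end{proof}

\subsection{Sofic approximations}\label{subsec:sofic}

A \emph{sofic approximation} of $G$ is a net $(V_i)_{i\in I}$ of non-empty finite sets with permutations $x\mapsto xg$ of $V_i$ for $g\in G$
such that $x1=x$ and, for fixed $g,g'\in G$, all but $o(|V_i|)$ points $x\in V_i$ satisfy
\[
(xg)g'=x(gg'),\qquad\text{and}\qquad xg\ne xg'\quad\text{if }g\ne g'.
\]
A group is \emph{sofic} if it has a sofic approximation. Sofic approximations restrict to subgroups.
In Setup~\ref{set:Farber} we take $V_i=G_i\backslash G$.

Let $C_*$ be a finite based free chain complex of left $\IZ G$-modules, $C_n=\IZ G^{k_n}$. Its differential $c_n$ is right multiplication by a matrix.
Let $S_n\subseteq G$ be the union of the supports of the entries. Replacing group elements by permutations yields
\[
\widetilde c_n[i]\colon\IZ[V_i]^{k_n}\to\IZ[V_i]^{k_{n-1}}.
\]
There is $\Lambda\ge1$ bounding the norms of all $\widetilde c_n[i]$ and $c_n^{(2)}$. Put $V_i^0=V_i$ and inductively
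\[
V_i^n=\{x\in V_i\mid xs\in V_i^{n-1}\text{ for }s\in S_n,\text{ and }(xs)s'=x(ss')\text{ for }s\in S_n,\ s'\in S_{n-1}\}.
\]
Then $|V_i\setminus V_i^n|=o(|V_i|)$, and the $\widetilde c_n[i]$ restrict to the differentials $c_n[i]$ of a based chain complex
$C[i]_*$ with $C[i]_n=\IZ[V_i^n]^{k_n}$. In Setup~\ref{set:Farber} we have $V_i^n=V_i$ and $C[i]_*=\IZ\otimes_{\IZ G_i}C_*$.

The following is the usual approximation argument of L\"uck~\cite{L94} and Elek--Szab\'o~\cite{ES}.

\begin{lemma}\label{lem:spectral}
We have $b_n^{(2)}(C_*)=\lim_i\rk(H_n(C[i]_*))/|V_i|$, and for $\delta>0$
\[
0\le\limsup_{i\in I}\frac{\ln\det(c_n[i])}{|V_i|}\le\ln{\det}_{\caln(G)}\bigl(c_n^{(2)}\bigr)\le\lim_{i\in I}\frac{\ln\det_\delta(c_n[i])}{|V_i|}.
\]
\end{lemma}
\begin{proof}
Let $\nu_i$ be the counting measure of the non-zero eigenvalues of $c_n[i]^*c_n[i]$, divided by $|V_i|$. Let $\nu$ be the
spectral measure of $(c_n^{(2)})^*c_n^{(2)}$ for the von Neumann trace, with the atom at $0$ removed. We regard both as measures on $[0,\Lambda^2]$.

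The proportion of fixed points of a given word in the permutations and their inverses tends to $1$ if the word is trivial in $G$, and to $0$ otherwise.
Moreover $c_n[i]$, extended by zero, differs from $\widetilde c_n[i]$ in rank $o(|V_i|)$. Hence $\int t^l\,d\nu_i\to\int t^l\,d\nu$ for $l\ge1$, and so
$\int f\,d\nu_i\to\int f\,d\nu$ for continuous $f$ with $f(0)=0$. By Lemma~\ref{lem:volumes} we have $\int\ln t\,d\nu_i\ge0$, which implies
\[
\nu_i\bigl([0,\lambda]\bigr)\le\frac{k_n\ln(\Lambda^2)}{|\ln\lambda|}\qquad\text{for }0<\lambda<1.
\]
Since this bound is uniform in $i$ and $\nu(\{0\})=0$, convergence holds for all continuous $f$.
For $f=1$ we see that the normalized ranks of the differentials converge to their von Neumann ranks, which gives the claim about $b_n^{(2)}$.
For $f(t)=\frac12\ln(t+\delta)$ we get
\[
\lim_{i\in I}\frac{\ln\det_\delta(c_n[i])}{|V_i|}=\frac12\int\ln(t+\delta)\,d\nu.
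\]
As $\delta$ decreases to $0$, the right side decreases to $\ln\det_{\caln(G)}(c_n^{(2)})$. Since $1\le\det(c_n[i])\le\det_\delta(c_n[i])$, all inequalities follow.
\end{proof}

\section{Proof of the main Theorem~\ref{the:main}}

\begin{remark}[Strategy]
We show that the cycles of $X[i]$ have a sublattice of height at most about $\epsilon[G:G_i]$ on which there is an integral
filling map whose norm is bounded independently of $i$. In contrast to cheap rebuilding, we need no control on how this bound depends on $\epsilon$.
The existence of such fillings can be expressed by saying that homology with certain twisted coefficients lies in a Serre class. So it passes through
spectral sequences without finiteness assumptions, just as dimension zero does for $L^2$-Betti numbers in~\cite[Chapter~6]{L02} and~\cite{BFS}.
For amenable groups we obtain the fillings by collapsing F{\o}lner tiles, an idea used in various forms in~\cite{Sauer,KKN,LLMSU2}.
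Finally Lemma~\ref{lem:filling} turns fillings into a single inequality between volumes, from which the statements about torsion, regulators and determinants all follow.
\end{remark}

\subsection{Negligible functors}

Fix a group $G$ with a sofic approximation $(V_i)_{i\in I}$. A \emph{family} is a collection of lattices $L=(L_i)_{i\in I}$.
We write $L'\subseteq L$ if $L'_i\subseteq L_i$ for all $i$, with the induced inner products. By a \emph{functor} $\calf$ we mean a contravariant functor from
families and inclusions to abelian groups. We write $\xi|_{L'}$ for the image of $\xi\in\calf(L)$ in $\calf(L')$.
Kernels, cokernels and direct sums of functors are formed for each $L$ separately.

\begin{definition}[Negligible functor]
We call $\calf$ \emph{negligible} if for every family $L$, every $\xi\in\calf(L)$ and every $\epsilon>0$ there is $L'\subseteq L$ with
\[
\xi|_{L'}=0\qquad\text{and}\qquad\limsup_{i\in I}\frac{\hgt(L_i:L_i')}{|V_i|}\le\epsilon.
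\]
\end{definition}

\begin{lemma}\label{lem:Serre}
Subfunctors, quotients, extensions and arbitrary direct sums of negligible functors are negligible.
In particular, if on some page of a first quadrant spectral sequence of functors all terms of total degree $n$ are negligible, then so is the abutment in degree $n$.
\end{lemma}
\begin{proof}
Subfunctors and quotients are clear. Let $0\to\calf'\to\calf\to\calf''\to0$ be exact with $\calf'$ and $\calf''$ negligible, and let $\xi\in\calf(L)$.
Using $\epsilon/2$, choose $L'\subseteq L$ on which the image of $\xi$ in $\calf''$ vanishes. Then $\xi|_{L'}\in\calf'(L')$. Using $\epsilon/2$ again, choose
$L''\subseteq L'$ on which this element vanishes, and apply Lemma~\ref{lem:height}~\eqref{height:add}.
An element of a direct sum lies in a finite subsum, which is an iterated extension.
\end{proof}

\begin{definition}[The coefficient functor]
For a family $L$ consider the abelian group of all collections $u=(u_i)$ of homomorphisms $u_i\colon L_i\to\IZ[V_i]$ with $\sup_i\|u_i\|<\infty$.
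Let $\calm(L)$ be its quotient by the subgroup of those $u$ for which only $o(|V_i|)$ of the $|V_i|$ coordinate functions $L_i\to\IZ$ of $u_i$ are non-zero.
\end{definition}

Composing $u_i$ with the permutation given by $g$ defines $[u]g\in\calm(L)$. Since $(xg)g'=x(gg')$ for all but $o(|V_i|)$ points, this is a genuine action.
Thus $\calm$, with the maps given by restricting homomorphisms, is a functor to right $\IZ G$-modules. Its restriction to a subgroup is the coefficient functor of the restricted sofic approximation.
Homology groups with coefficients in $\calm(L)$ are functors in $L$, and so are all spectral sequences which are natural in the coefficient module.

\subsection{Amenable groups}

Let $N$ be a group with a sofic approximation. We compute $H_*(N;\calm(L))$ from the complex $\calm(L)\otimes_{\IZ N}\IZ[N^{*+1}]$ given by the homogeneous standard resolution.
The tuples $(1,s_1,\dots,s_n)$ form a $\IZ N$-basis in degree $n$. So an $n$-cycle has the form
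\begin{equation}\label{eq:cycle}
z=\sum_{\sigma\in\Sigma}[u^\sigma]\otimes\sigma
\end{equation}
for a finite set $\Sigma$ of such tuples. We combine the $u_i^\sigma$ into maps $u_i\colon L_i\to\IZ[V_i\times\Sigma]$ and choose $U\ge1$ with $\|u_i\|\le U$ for all $i$.

\begin{lemma}[Collapsing]\label{lem:collapse}
Let $T\subseteq N$ be finite and let $\tau_i\colon V_i\to T$ be arbitrary maps. Define $\kappa_i\colon V_i\times\Sigma\to V_i\times N^{n+1}$ by
\[
\kappa_i\bigl(x,(1,s_1,\dots,s_n)\bigr)=
\Bigl(x\tau_i(x),\ \bigl(1,\tau_i(x)^{-1}s_1\tau_i(xs_1),\dots,\tau_i(x)^{-1}s_n\tau_i(xs_n)\bigr)\Bigr),
\]
and let $m_i$ be the number of its values. Then there is $L'\subseteq L$ such that $z|_{L'}$ is a boundary and
$\hgt(L_i:L'_i)\le U\sqrt{m_i\,|\Sigma|\,|V_i|}$.
\end{lemma}
\begin{proof}
For $g\in N$ and $t\in T$ let $e(g,t)$ be the natural additive endomorphism of $\calm$, written on the right, given by the coordinate projections of $\IZ[V_i]$ onto the span of
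$\{x\mid\tau_i(xg)=t\}$. These are commuting idempotents. For fixed $g$ they are pairwise orthogonal and add up to the identity. Since $(xg)g'=x(gg')$ for all but $o(|V_i|)$ points,
\begin{equation}\label{eq:equivariance}
(\mu g)\,e(g',t)=\bigl(\mu\,e(gg',t)\bigr)g\qquad\text{for }\mu\in\calm(L).
\end{equation}
For $\mathbf g=(g_0,\dots,g_n)\in N^{n+1}$ and $\mathbf t=(t_0,\dots,t_n)\in T^{n+1}$ put $e(\mathbf g,\mathbf t)=\prod_je(g_j,t_j)$. Define in every degree
\begin{align*}
\Phi(\mu\otimes\mathbf g)&=\sum_{\mathbf t}\mu\,e(\mathbf g,\mathbf t)\otimes(g_0t_0,\dots,g_nt_n),\\
\Psi(\mu\otimes\mathbf g)&=\sum_{\mathbf t}\sum_{j=0}^n(-1)^j\,\mu\,e(\mathbf g,\mathbf t)\otimes(g_0,\dots,g_j,g_jt_j,\dots,g_nt_n).
\end{align*}
By~\eqref{eq:equivariance} these maps are well-defined on the tensor product over $\IZ N$. They are natural in $L$. We claim
\[
\partial\Psi+\Psi\partial=\Phi-\id.
\]
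It suffices to check this on elements $\mu\otimes\mathbf g$ with $\mu=\mu\,e(\mathbf g,\mathbf t)$ for one $\mathbf t$. For such an element only this $\mathbf t$ contributes to the sums,
and for each face of $\mathbf g$ only the corresponding face of $\mathbf t$ contributes. So the claim is the usual prism identity.

Now move $t_0$ across the tensor sign in the formula for $\Phi$. This shows that $\Phi(z)$, written in the form~\eqref{eq:cycle}, is represented by the maps $(\kappa_i)_*\circ u_i$.
Put $L_i'=\ker((\kappa_i)_*\circ u_i)$. Then $\Phi(z|_{L'})=0$, and hence $z|_{L'}=-\partial\Psi(z|_{L'})$. The height is estimated by Lemma~\ref{lem:height}~\eqref{height:ker}.
\end{proof}

\begin{lemma}\label{lem:amenable}
Let $N$ be infinite. Then $H_0(N;\calm)$ is negligible. If $N$ is amenable, then $H_n(N;\calm)$ is negligible for all $n\ge0$.
\end{lemma}
\begin{proof}
Fix $z$, $\Sigma$ and $U$ as above, and let $\eta>0$. By Lemma~\ref{lem:collapse} it suffices to find $T$ and $\tau_i$ with
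\begin{equation}\label{eq:few}
\limsup_{i\in I}\frac{m_i}{|V_i|}\le(1+|\Sigma|)\,\eta.
\end{equation}
Choose a finite set $S\subseteq N$ with $|S|\ge1/\eta$ containing $1$ and all entries of the tuples in $\Sigma$.

First let $n=0$, so that $m_i$ is at most the number of values of $x\mapsto x\tau_i(x)$. Put $T=SS^{-1}$. Let $V_i'$ consist of those $x$ for which $s\mapsto xs$ is injective on $S$ and
$(xs){s'}^{-1}=x(s{s'}^{-1})$ for all $s,s'\in S$. Choose a maximal subset $Y_i\subseteq V_i'$ such that the sets $yS$, $y\in Y_i$, are pairwise disjoint. Then $|Y_i|\le\eta|V_i|$.
For $x\in V_i'$ there are $y\in Y_i$ and $s,s'\in S$ with $xs=ys'$. Put $\tau_i(x)=s{s'}^{-1}$, so that $x\tau_i(x)=y$. Define $\tau_i$ arbitrarily on the remaining $o(|V_i|)$ points.
Then~\eqref{eq:few} holds.

Now let $N$ be amenable and $n$ arbitrary. Choose a non-empty finite set $T\subseteq N$ with $\sum_{s\in S}|sT\mathbin{\triangle}T|\le\eta|T|$. Call $x\in V_i$ \emph{regular} if
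$g\mapsto xg$ is injective on $S\cup ST$ and $(xs)t=x(st)$ for $s\in S$, $t\in T$. All but $o(|V_i|)$ points are regular.
We use the device known as min-wise hashing~\cite{Broder}. Choose a linear order on $V_i$ uniformly at random, and let $\tau_i(x)$ be an element $t\in T$ for which $xt$ is minimal.
Call $x$ \emph{good} if it is regular and
\[
s\tau_i(xs)=\tau_i(x)\qquad\text{for all }s\in S.
\]
For regular $x$ the elements $\tau_i(x)$ and $s\tau_i(xs)$ are the minimizers of $g\mapsto xg$ on $T$ and on $sT$ respectively. They agree if the minimizer on $T\cup sT$, which is uniformly distributed,
lies in $T\cap sT$. Hence a regular point fails to be good with probability at most $\eta$. Fix an order for which at most $\eta|V_i|$ regular points fail to be good.

Put $\gamma(x)=x\tau_i(x)$. If $x$ is good, then $\kappa_i(x,\sigma)=(\gamma(x),(1,\dots,1))$ for all $\sigma\in\Sigma$, and
\[
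\gamma(xs)=x\bigl(s\tau_i(xs)\bigr)=\gamma(x)\qquad\text{for all }s\in S.
\]
So the fiber of $\gamma$ through a good point has at least $|S|$ elements. Thus the good points contribute at most $|V_i|/|S|\le\eta|V_i|$ values of $\kappa_i$.
Every other point contributes at most $|\Sigma|$ values. This proves~\eqref{eq:few}.
\end{proof}

\subsection{Group actions and fibrations}

\begin{proposition}\label{pro:classes}
Let $N\in\cala_d$. For every sofic approximation of $N$ and every $n\le d$ the functor $H_n(N;\calm)$ is negligible.
\end{proposition}
\begin{proof}
Let $\calb_d$ be the class of groups for which the conclusion holds. It suffices to show that $(\calb_d)_{d\ge0}$ satisfies (A1) and (A2). Property (A1) is Lemma~\ref{lem:amenable}.

Let $N$ and $\Omega$ be as in (A2), with the isotropy groups $N_\sigma$ of the $p$-cells in $\calb_{d-p}$, and fix a sofic approximation of $N$. There is a natural spectral
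sequence~\cite[Section~VII.7]{Brown}
\[
E^1_{p,q}=\bigoplus_\sigma H_q(N_\sigma;\calm)\ \Longrightarrow\ H^N_{p+q}(\Omega;\calm),
\]
where $\sigma$ runs through representatives of the orbits of $p$-cells. By Lemma~\ref{lem:Serre} the functor $H_n^N(\Omega;\calm)$ is negligible for $n\le d$.
The mapping cone of the augmentation $C_*(\Omega)\to\IZ$ consists of free abelian groups and has no homology in degrees $\le d$. Hence its tensor product with $\calm(L)$ has no homology in
these degrees, and the hyperhomology of $N$ with coefficients in this tensor product vanishes there too. So $H_n^N(\Omega;\calm)\to H_n(N;\calm)$ is surjective for $n\le d$, and $N\in\calb_d$.
\end{proof}

\begin{proposition}\label{pro:fibrations}
Under the hypotheses of Theorem~\ref{the:main}, the functor $H_n(\calm\otimes_{\IZ G}C_*(\overline X))$ is negligible for every sofic approximation of $G$ and every $n\le d$.
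\end{proposition}
\begin{proof}
We use Lemma~\ref{lem:Serre} in each of the following steps.

Let $A$ be an abelian group with trivial $N$-action. Choose an exact sequence $0\to A_1\to A_0\to A\to0$ with $A_0$ and $A_1$ free abelian, again with trivial action.
Then $\Tor_p^{\IZ N}(\calm,A_j)$ is a direct sum of copies of $H_p(N;\calm)$. By Proposition~\ref{pro:classes} and the exact sequence
\[
\Tor_p^{\IZ N}(\calm,A_0)\to\Tor_p^{\IZ N}(\calm,A)\to\Tor_{p-1}^{\IZ N}(\calm,A_1)
\]
the middle term is negligible for $p\le d$. By induction over the length of a filtration the same holds if $N$ acts nilpotently on $A$.

Put $D_*=\calm\otimes_{\IZ N}C_*(\overline F)$. The universal coefficient spectral sequence
\[
E^2_{p,q}=\Tor_p^{\IZ N}\bigl(\calm,H_q(\overline F)\bigr)\ \Longrightarrow\ H_{p+q}(D_*)
\]
shows that $H_n(D_*)$ is negligible for $n\le d$.

The group $H/N$ acts on $D_*$ by $h(\mu\otimes x)=\mu h^{-1}\otimes hx$. Since $C_q(\overline F)$ is $\IZ H$-free, each $D_q$ is induced from the trivial subgroup of $H/N$.
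So there is a spectral sequence~\cite[Section~VII.5]{Brown}
\[
E^2_{p,q}=H_p\bigl(H/N;H_q(D_*)\bigr)\ \Longrightarrow\ H_{p+q}\bigl(\calm\otimes_{\IZ H}C_*(\overline F)\bigr)=H_{p+q}(F;\calm).
\]
The term $E^2_{p,q}$ is a subquotient of a direct sum of copies of $H_q(D_*)$. Hence the homology with local coefficients $H_n(F;\calm)$ is negligible for $n\le d$.

Finally, filter the total space by the preimages of the skeleta of $B$. This gives the Serre spectral sequence with local coefficients,
which is natural in the coefficient module. Its term $E^1_{p,q}$ is a direct sum of copies of $H_q(F;\calm)$, one for each $p$-cell of $B$, and it converges to
$H_{p+q}(X;\calm)=H_{p+q}(\calm\otimes_{\IZ G}C_*(\overline X))$.
\end{proof}

\subsection{Proof of a chain complex version}

\begin{proposition}\label{pro:chain}
Let $G$ be a group with a sofic approximation $(V_i)_{i\in I}$, and let $C_*$ be a finite based free $\IZ G$-chain complex such that
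$H_n(\calm\otimes_{\IZ G}C_*)$ is negligible for $n\le d$. Let $C[i]_*$ be as in Subsection~\ref{subsec:sofic}. Then:
\begin{enumerate}
\item\label{chain:small} For $n\le d$ we have $b_n^{(2)}(C_*)=0$, and each of
\[
\mg(H_n(C[i]_*)),\quad\dim_KH_n(C[i]_*;K),\quad\ln|\tors(H_n(C[i]_*))|,\quad\ln R_n(C[i]_*)
\]
is $o(|V_i|)$.
\item\label{chain:det} For $n\le d$ we have $\lim_i\ln\det(c_{n+1}[i])/|V_i|=\ln\det_{\caln(G)}(c_{n+1}^{(2)})$.
\item\label{chain:rho} If $C_n=0$ for $n>d$, then $C_*$ is $\det$-$L^2$-acyclic and
\[
\rho^{(2)}(C_*;\caln(G))=\lim_{i\in I}\frac{\rho^{(2)}(C[i]_*;\caln(\{1\}))}{|V_i|}=\lim_{i\in I}\frac{\rho^\IZ(C[i]_*)}{|V_i|}=0.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $B_n[i]\subseteq\overline B_n[i]\subseteq Z_n[i]$ be the lattices associated to $C[i]_*$. For a lattice $A$ put $v_i(A)=\ln\vol(A)/|V_i|$.

\smallskip\noindent\emph{Step 1: Fillings.}
Let $n\le d$ and $\epsilon>0$. We construct a number $\Theta$, subgroups $P_i\subseteq B_n[i]$ and homomorphisms $h_i\colon P_i\to C[i]_{n+1}$ of norm $\le\Theta$ such that
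$c_{n+1}[i]\circ h_i$ is the inclusion and
\begin{equation}\label{eq:P}
\limsup_{i\in I}\frac{\hgt(Z_n[i]:P_i)}{|V_i|}\le\epsilon.
\end{equation}
Consider the family $L_i=Z_n[i]$. The inclusions $\iota_i\colon L_i\to\IZ[V_i]^{k_n}$ represent a cycle in $\calm(L)^{k_n}=\calm(L)\otimes_{\IZ G}C_n$.
By hypothesis it becomes a boundary on some $L'\subseteq L$ with $\limsup_i\hgt(L_i:L_i')/|V_i|\le\epsilon$. This means that there are a number $\Theta$ and homomorphisms
$\widetilde h_i\colon L_i'\to\IZ[V_i]^{k_{n+1}}$ of norm $\le\Theta$ such that
\[
\widetilde c_{n+1}[i]\circ\widetilde h_i-\iota_i|_{L_i'}
\]
has only $o(|V_i|)$ non-zero coordinate functions. Let $P_i\subseteq L_i'$ be the common kernel of these and of those coordinate functions of $\widetilde h_i$
which belong to points of $V_i\setminus V_i^{n+1}$. Altogether these are $o(|V_i|)$ homomorphisms to $\IZ$ of norm $\le\Lambda\Theta+1$. Hence $\hgt(L'_i:P_i)=o(|V_i|)$, and~\eqref{eq:P}
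follows from Lemma~\ref{lem:height}~\eqref{height:add}. Take $h_i=\widetilde h_i|_{P_i}$.

\smallskip\noindent\emph{Step 2: Betti numbers.}
Since $P_i\subseteq B_n[i]\subseteq Z_n[i]$, Lemma~\ref{lem:height}~\eqref{height:vol} gives $\rk(H_n(C[i]_*))\le\hgt(Z_n[i]:P_i)$. As $\epsilon$ is arbitrary,
\begin{equation}\label{eq:Betti}
\rk(H_n(C[i]_*))=o(|V_i|)\qquad\text{for all }n\le d.
\end{equation}
By Lemma~\ref{lem:spectral} we get $b_n^{(2)}(C_*)=0$ for $n\le d$.

\smallskip\noindent\emph{Step 3: The volume inequality.}
Fix $n\le d$ and put $\Delta=\ln\det_{\caln(G)}(c_{n+1}^{(2)})$, a real number by Lemma~\ref{lem:spectral}. Consider any subgroups
\[
B_n[i]\subseteq A'_i\subseteq Z_n[i]\qquad\text{and}\qquad A_i\subseteq Z_{n+1}[i]
\]
such that $b_i=\rk(Z_{n+1}[i])-\rk(A_i)$ is $o(|V_i|)$. We claim
\begin{equation}\label{eq:key}
\Delta\le\liminf_{i\in I}\bigl(v_i(A_i')+v_i(A_i)\bigr).
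\end{equation}
Given $\epsilon>0$, choose $\Theta$, $P_i$ and $h_i$ as in Step~1, and put $\epsilon_i=\hgt(Z_n[i]:P_i)/|V_i|$. By Lemma~\ref{lem:height}~\eqref{height:vol} we have
$v_i(P_i)\le v_i(A_i')+\epsilon_i$ and $\rk(B_n[i])-\rk(P_i)\le\epsilon_i|V_i|$. So Lemma~\ref{lem:filling} yields for $0<\delta\le1$
\begin{multline*}
\frac{\ln\det_\delta(c_{n+1}[i])}{|V_i|}\le v_i(A_i')+v_i(A_i)+\epsilon_i\Bigl(1+\tfrac12\ln(1+\Lambda^2)\Bigr)\\
+\frac{b_i}{2|V_i|}\ln(1+\Theta^2\Lambda^2)+\frac{k_{n+1}}2\ln(1+\delta\Theta^2).
\end{multline*}
The number $\Theta$ depends on $\epsilon$, but not on $i$ or $\delta$. Lemma~\ref{lem:spectral} and~\eqref{eq:P} therefore give
\[
\Delta\le\liminf_{i\in I}\bigl(v_i(A_i')+v_i(A_i)\bigr)+\epsilon\Bigl(1+\tfrac12\ln(1+\Lambda^2)\Bigr)+\frac{k_{n+1}}2\ln(1+\delta\Theta^2).
\]
Let first $\delta\to0$ and then $\epsilon\to0$. This proves~\eqref{eq:key}.

\smallskip\noindent\emph{Step 4: Four choices of $(A_i',A_i)$.}
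We use the formulas of Lemma~\ref{lem:volumes}.

For $(B_n[i],Z_{n+1}[i])$ the inequality~\eqref{eq:key} says $\Delta\le\liminf_i\ln\det(c_{n+1}[i])/|V_i|$.
Together with Lemma~\ref{lem:spectral} this proves assertion~\eqref{chain:det}, that is,
\begin{equation}\label{eq:limit}
\lim_{i\in I}\bigl(v_i(B_n[i])+v_i(Z_{n+1}[i])\bigr)=\Delta.
\end{equation}
For the other three choices we compare~\eqref{eq:key} with~\eqref{eq:limit}. The choice $(\overline B_n[i],Z_{n+1}[i])$ gives
\[
\limsup_{i\in I}\frac{\ln|\tors(H_n(C[i]_*))|}{|V_i|}=\limsup_{i\in I}\bigl(v_i(B_n[i])-v_i(\overline B_n[i])\bigr)\le0.
\]
The choice $(Z_n[i],Z_{n+1}[i])$ gives
\[
\liminf_{i\in I}\frac{\ln R_n(C[i]_*)}{|V_i|}\ge\liminf_{i\in I}\bigl(v_i(Z_n[i])-v_i(B_n[i])\bigr)\ge0.
\]
If $n+1\le d$, the choice $(B_n[i],\overline B_{n+1}[i])$ is allowed by~\eqref{eq:Betti} and gives
\[
\limsup_{i\in I}\frac{\ln R_{n+1}(C[i]_*)}{|V_i|}=\limsup_{i\in I}\bigl(v_i(Z_{n+1}[i])-v_i(\overline B_{n+1}[i])\bigr)\le0.
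\]
In degree zero $R_0(C[i]_*)=\vol(\overline B_0[i])^{-1}\le1$ by (V1). Hence the logarithms of torsion and regulators are $o(|V_i|)$ in all degrees $\le d$.
The rest of assertion~\eqref{chain:small} follows from~\eqref{eq:Betti} and
\[
\mg(H_n)\le\rk(H_n)+\frac{\ln|\tors(H_n)|}{\ln2},\qquad\dim_KH_n(-;K)\le\mg(H_n)+\mg(H_{n-1}).
\]

\smallskip\noindent\emph{Step 5: Torsion invariants.}
Suppose $C_n=0$ for $n>d$. Then $C_*$ is $L^2$-acyclic by Step~2 and of determinant class by Lemma~\ref{lem:spectral}.
The alternating sum of the limits in assertion~\eqref{chain:det} is the first equation of assertion~\eqref{chain:rho}.
The other two follow from assertion~\eqref{chain:small} and the last formula of Lemma~\ref{lem:volumes}.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{the:main}}

\begin{proof}[Proof of Theorem~\ref{the:main}]
Let $C_*$ be the cellular $\IZ G$-chain complex of the $(d+1)$-skeleton of $\overline X$, with a cellular basis. It is finite, and with any coefficients it has the
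same homology as $C_*(\overline X)$ in degrees $\le d$. By Proposition~\ref{pro:fibrations} it satisfies the hypothesis of Proposition~\ref{pro:chain} for every sofic approximation of $G$.

In Setup~\ref{set:Farber} take $V_i=G_i\backslash G$. Then $|V_i|=[G:G_i]$, and $C[i]_*$ is the based cellular chain complex of the $(d+1)$-skeleton of $X[i]$.
So Proposition~\ref{pro:chain} gives assertions~\eqref{main:mg} to~\eqref{main:rho}. Applied to an arbitrary sofic approximation, it gives assertion~\eqref{main:L2}.
\end{proof}

\end{document}
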